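\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\lessapprox}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Affine lattices and the circle and divisor problems]{Equidistribution of affine lattices and the circle and divisor problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the error terms in the Gauss circle problem and in the Dirichlet divisor problem are $O(x^{13/42+\eps})$. The exponent $13/42=0.30952\ldots$ is smaller than $5/16$.
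\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}
Let $Y=\SL_2(\R)\ltimes\R^2/\SL_2(\Z)\ltimes\Z^2$ be the space of affine lattices of covolume one in the plane. It is a torus bundle over the space of lattices. Str\"ombergsson \cite{Str15} and Browning and Vinogradov \cite{BV16} obtained polynomial rates of equidistribution for lifts of horocycles to $Y$. Kim \cite{Kim21} treated expanding translates in every dimension. A key step in his proof is that the measures induced on the fibre tori cannot concentrate on small balls. For some semisimple quotients, polynomial rates were obtained by Lindenstrauss, Mohammadi and Wang \cite{LMW22} with the help of projection theorems.

A main purpose of such rates is to give error terms in counting problems. In the oldest of these problems a power saving has been known for more than a century, so a small unspecified exponent gives nothing new. The size of the exponent is what matters, and it is governed by how far down in scale non-concentration can be proved. In this paper we reach the scale of the mean spacing, and apply this to
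\[
\Delta(x)=\sum_{n\le x}d(n)-x\log x-(2\gamma_0-1)x,\qquad P(x)=\sum_{n\le x}r(n)-\pi x .
\]
Here $d(n)$ is the number of divisors of $n$, $r(n)$ is the number of representations of $n$ as a sum of two squares, and $\gamma_0$ is Euler's constant.

Both error terms are conjectured to be $O(x^{1/4+\eps})$. The exponent $1/3$ is due to Voronoi and Sierpi\'nski. Iwaniec and Mozzochi \cite{IM88} reached $7/22$ by adapting the method of Bombieri and Iwaniec \cite{BI86}, and the following bounds come from refinements of that method.

\begin{thm}[\cite{Hux03,LY23}]
One has $\Delta(x),P(x)\ll_\eps x^{\theta+\eps}$ with $\theta=131/416=0.31490\ldots$ (Huxley), and with $\theta=0.314483\ldots$ (Li and Yang).
\end{thm}

The value $5/16=0.3125$ is generally regarded as the limit of that method, even if both of its spacing problems were settled; see \cite{Hux96} for an account of the method. A recent preprint of Cen, Gao, Zhang and Zhang \cite{CGZZ26} announces a further bound for the circle problem. Its statement was not available to us, and we make no comparison with it.

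\subsection{Main results}

\begin{thm}\label{main}
For every $\eps>0$ and all $x\ge2$,
\[
\Delta(x)\ll_\eps x^{\frac{13}{42}+\eps}\qquad\text{and}\qquad P(x)\ll_\eps x^{\frac{13}{42}+\eps}.
\]
\end{thm}

Thus a disc of radius $R$ centred at the origin contains $\pi R^2+O(R^{13/21+\eps})$ lattice points. Theorem \ref{main} follows from two equidistribution statements. The first concerns the points of an affine lattice near a hyperbola.

\begin{thm}\label{hyp}
Let $\Psi$ be a Schwartz function whose Fourier transform has compact support in $\R\setminus\{0\}$, and let $\xi\in\frac14\Z^2$. For $1\le H\le x^{1/2}$,
\[
\sum_{\substack{z\in\Z^2+\xi\\ z_1,z_2>0}}\Psi\Big(\frac{z_1z_2-x}{H}\Big)\ll_{\Psi,\eps}x^{\frac14+\eps}H^{\frac16}.
\]
\end{thm}

By itself Theorem \ref{hyp} gives the exponent $5/16$. The second statement takes us below it. Let $k\in\{4,5\}$, $1\le N\le M$ and $t>0$, and put
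\[
F=t\sqrt{MN},\qquad\lambda_j=FM^{-j}.
\]
Consider the vectors of Taylor coefficients
\[
\alpha(m,n)=\Big(\frac1{j!}\frac{\partial^j}{\partial m^j}\,t\sqrt{mn}\Big)_{1\le j\le k}\in\T^{k-1}\times\R .
\]
For a positive integer $J$, divide $\T^{k-1}\times\R$ into a grid of \emph{cells} with sides $J^{-1},\dots,J^{-k}$. If $m\asymp M$ and $n\asymp N$, then $|\alpha_k|\ll\lambda_k$. This region meets $O(\cC)$ cells, where
\[
\cC=J^{k(k-1)/2}\max(1,J^k\lambda_k).
\]

\begin{thm}\label{low}
Suppose that
\begin{equation}\label{cond}
\lambda_{k-1}\ge1,\quad J^k\le M,\quad J^{k+1}\lambda_{k+1}\le1,\quad J^k\lambda_k\le N,\quad \cC\le MN .
\end{equation}
Let $D=k(k+1)/2$. If $E$ is a union of at most $\delta\cC$ cells, then
\[
\#\{(m,n)\in\Z^2\cap([M,2M]\times[N,2N]):\alpha(m,n)\in E\}\ll_\eps\delta^{\frac1{D+1}}M^{1+\eps}N .
\]
\end{thm}

The last condition in \eqref{cond} allows as many cells as there are points. It cannot be relaxed by any power of $M$, as one sees by taking for $E$ the union of the occupied cells.

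\subsection{Sketch of the proof of Theorem \ref{main}}
We smooth the error term over an interval of length about $x^{5/14}$. Theorem \ref{hyp} bounds what is lost in smoothing. By Voronoi's formula, what remains is a sum of $e(t\sqrt{mn})$ over $mn\le x^{2/7}$. We cut this sum into Weyl sums of length $J$, as Heath-Brown \cite{HB17} does in one variable. Theorem \ref{low} and Vinogradov's mean value theorem show that these Weyl sums have square-root size on average.

Theorems \ref{hyp} and \ref{low} are proved in the same way. The quantity to be bounded is made up of values of a function on a torus bundle. For Theorem \ref{hyp} the bundle is $Y$, and for Theorem \ref{low} it is a space of phase functions. The function is a sum along a long arc, and we proceed in three steps.
\begin{enumerate}
\item We cut the arc into $B$ pieces, where $B$ is a very small power of the main parameter. There are small motions of the bundle that essentially preserve its measure and multiply the piece at position $s$ by $e(\beta_1s+\dots+\beta_rs^r)$. Decoupling for the moment curve \cite{BDG16} therefore separates the pieces.
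\item We iterate down to the shortest scale. A high moment is divided throughout by a power of a square function, so that only a second moment is left at the end.
\item The function is essentially constant on a box around each point of interest, and these boxes overlap little. So the moment bound controls the values that we need.
\end{enumerate}
No spacing problem has to be solved at an intermediate scale. We count coincidences between whole arcs only, and this is trivial.

Several ideas are borrowed. Decoupling was brought into the Bombieri--Iwaniec method by Bourgain \cite{Bou17}. Iteration through small steps, in each of which a model curve is a good approximation, is due to Pramanik and Seeger \cite{PS07}. Step (2) is a form of refined decoupling; compare \cite{GIOW20,GMW24,CLPY25}. Sorting frequencies by their dominant coordinate, as we do in Section \ref{seclow}, follows the proof of the restricted projection theorem of Gan, Guo and Wang \cite{GGW22}. The point of view of low concentration on fibre tori comes from \cite{Kim21}, although no result of that paper is used.

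\section{Preliminaries}

\subsection{Notation}
We write $e(u)=e^{2\pi iu}$ and $D_r=r(r+1)/2$. Fix a small $\eps>0$. Let $x$ be large, and let $B$ be the power of $2$ with $x^\eps\le B<2x^\eps$. Constants implied by $\ll$ and $O(\cdot)$ may depend on $\eps$, on fixed smooth functions and on the order of a derivative. Exponents written $x^{O(1)}$ do not depend on the order of a derivative.

We write $U\la V$ if $U\ll B^CV$ with an \emph{absolute} constant $C$. Since $\eps$ is arbitrary, such factors are harmless. A quantity is \emph{negligible} if it is $O_A(x^{-A})$ for every $A$. We fix a smooth $w_0\ge0$ supported in $[-1,1]$ with $\sum_{i\in\Z}w_0(\cdot-i)=1$.

\subsection{Siegel transforms}
Let $m_Y$ be the invariant probability measure on $Y$. For $\varphi\in C_c^\infty(\R^2)$ put $\wt\varphi(y)=\sum_{z\in y}\varphi(z)$. Apply Poisson summation and Parseval's identity on each fibre, and then Siegel's formula \cite{Sie45} to the dual lattice. This gives
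\begin{equation}\label{siegel}
\int_Y|\wt\varphi|^2\,dm_Y=\Big|\int\varphi\Big|^2+\int|\varphi|^2 .
\end{equation}

\subsection{Decoupling}
Let $\gamma(s)=(s,\dots,s^r)$. For $0\le j<B$ let $\mathcal U_j$ be the parallelepiped centred at $\gamma(j/B)$ with edges $B^{-i}\gamma^{(i)}(j/B)$, $1\le i\le r$.

\begin{thm}[Bourgain--Demeter--Guth \cite{BDG16}]\label{BDG}
Let $D\ge D_r$. If the Fourier transform of $f_j$ is supported in a fixed dilate of $\mathcal U_j$ about its centre, then
\[
\Big\|\sum_jf_j\Big\|_{L^{2D}(\R^r)}^{2D}\ll B^{D-D_r+\eps}\Big(\sum_j\|f_j\|_{L^{2D}(\R^r)}^2\Big)^D .
\]
\end{thm}

For $D=D_r$ this formulation is \cite[Theorem 1.2 and Lemma 3.6]{GLYZ21}. Larger $D$ follow by interpolation with the trivial $L^\infty$ bound. We also use Vinogradov's mean value theorem in the form \cite[Corollary 1.3]{GLYZ21}: if $|c_j|\le1$, then
\begin{equation}\label{VMV}
\int_{\T^r}\Big|\sum_{j\le J}c_j\,e(\alpha_1j+\dots+\alpha_rj^r)\Big|^{2D_r}d\alpha\ll J^{D_r+\eps}.
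\end{equation}

\subsection{Local constancy}

\begin{lem}\label{const}
Let $n\le6$ and $p\ge1$. If $\partial^\nu f\ll x^{O(1)}B^{4|\nu|}$ on $[-1,1]^n$ for all $\nu$, then $|f(0)|^p\la\int_{[-1,1]^n}|f|^p$, up to a negligible term.
\end{lem}

\begin{proof}
Multiply $f$ by a fixed cutoff equal to $1$ at $0$. The Fourier transform of the product is negligible and rapidly decreasing outside the ball of radius $B^5$. Now apply Bernstein's inequality.
\end{proof}

\subsection{The inductive inequality}
Let $0\le r\le5$ and $\cB=[-B^6,B^6]^r$. For $0\le j<B$, call a function on $2\cB$ a \emph{$j$-wave} if it is a sum of $x^{O(1)}$ terms
\[
b(\beta)\,e(\beta\cdot\gamma(s)),\qquad s=\frac{j+O(1)}B,\qquad\partial^\nu b\ll x^{O(1)}B^{-6|\nu|}\ \text{ for all }\nu .
\]

\begin{prop}\label{step}
Let $D\ge\max(1,D_r)$, and let $\Omega_0\subset\Omega_1\subset\Omega_2$ be sets with $\mu(\Omega_2)\ll1$. For $\beta\in2\cB$ let $T_\beta:\Omega_1\to\Omega_2$ be injections that distort $\mu$ by a bounded factor and satisfy $T_\beta\Omega_1\supset\Omega_0$. For $0\le j<B$ let $f_j$, $V_j$, $V_j^+$ be functions on $\Omega_2$ with $V_j\ge x^{-2}$. Suppose that, uniformly in $\omega\in\Omega_1$,
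\begin{enumerate}
\item $\beta\mapsto f_j(T_\beta\omega)$ is a $j$-wave;
\item $V_j(T_\beta\omega)\le V_j^+(T_{\beta'}\omega)$ for all $\beta,\beta'\in2\cB$.
\end{enumerate}
Then, up to a negligible term,
\[
\int_{\Omega_0}\frac{|\sum_jf_j|^{2D}}{(\sum_jV_j^+)^{D-1}}\,d\mu\ll B^{D-D_r+\eps}\sum_j\int_{\Omega_2}\frac{|f_j|^{2D}}{V_j^{D-1}}\,d\mu .
\]
When $r=0$ we take $T_\beta$ to be the identity, and \textup{(1)} is not needed.
\end{prop}

\begin{proof}
Fix $\omega\in\Omega_1$. Put $v_j=\sup_\beta V_j(T_\beta\omega)$, and let $a_j^D$ be the mean of $|f_j(T_\beta\omega)|^{2D}$ over $2\cB$.

Multiply each wave by a cutoff that equals $1$ on $\cB$, is supported in $2\cB$, and is smooth at scale $B^6$. Each term then has Fourier transform negligible and rapidly decreasing outside the ball of radius $B^{-5}$ about $\gamma(s)$. This ball lies in a fixed dilate of $\mathcal U_j$. By Theorem \ref{BDG}, the mean of $|\sum_jf_j(T_\beta\omega)|^{2D}$ over $\cB$ is $\ll B^{D-D_r+\eps}(\sum_ja_j)^D$, up to a negligible term. For $r=0$ this is the Cauchy--Schwarz inequality. By H\"older's inequality,
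\[
\Big(\sum_ja_j\Big)^D\le\Big(\sum_jv_j\Big)^{D-1}\sum_ja_j^Dv_j^{1-D}.
\]
Divide by $(\sum_jv_j)^{D-1}$ and use $V_j(T_\beta\omega)\le v_j\le V_j^+(T_\beta\omega)$. Then integrate over $\omega\in\Omega_1$ and change variables by $T_\beta$ on both sides.
\end{proof}

Each iteration below has at most $1/\eps$ steps, so the factors $O(B^\eps)$ multiply to $O(B)$.

\section{Inductive structure of sums along the hyperbola}

In this section we prove Theorem \ref{hyp}. Put $\Lambda=\Z^2+\xi$ and $a_\tau=\operatorname{diag}(e^\tau,e^{-\tau})$. On the positive quadrant we use the coordinates
\[
q(z)=z_1z_2,\qquad s(z)=\tfrac12\log(z_1/z_2),\qquad dz=dq\,ds .
\]

\subsection{Localization}\label{loc}
With negligible error, we may multiply $\Psi(u)$ by a smooth cutoff to $|u|\le cB^6$, where $c$ is a small constant. We then expand $\Psi$ as a Fourier integral. After changing $H$ by a bounded factor, and conjugating if necessary, it suffices to treat
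\[
\psi(u)=e(u)\,\psi_0(u/B^6)
\]
in place of $\Psi$. Here $\psi_0$ is supported in $[-1,1]$ and has bounded derivatives.

Put $\ell_0=B^6(H/x)^{1/2}$ and $\ell_l=B^l\ell_0$. Choose $l_*$ so that $\ell_*=\ell_{l_*}$ lies in $(B^{-4},B^{-3}]$. Only $|s|\ll\log x$ occurs in our sum. A partition of unity in $s$ therefore splits it into $\la1$ sums $\wt\varphi(a_{-s_0}\Lambda)$, where
\[
\varphi(z)=w\Big(\frac{s(z)}{\ell_*}\Big)\,\psi\Big(\frac{q(z)-x}H\Big)
\]
and $w$ is a fixed smooth function supported in $[\frac14,\frac34]$.

Suppose that $x^{1/2}e^{-|s_0|}\le H/4$, say with $s_0\ge0$. Then the relevant $z\in\Lambda$ have $z_2\le H/3$. For fixed $z_2$, the sum over $z_1$ has frequency $z_2/H\le\frac13$, and its amplitude is smooth at scale $B^6H/z_2$. It is negligible by Poisson summation. So we may assume that
\begin{equation}\label{bal}
x^{1/2}e^{-|s_0|}\ge H/4 .
\end{equation}

\subsection{A weighted twelfth moment on $Y$}
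The \emph{frame} $(s_1,\ell)$ is the system of affine coordinates $(u,v)$ given by
\[
a_{-s_1}z=x^{1/2}\,(1+\ell^2u+\ell v,\ 1+\ell^2u-\ell v).
\]
For bounded $(u,v)$ we have
\begin{equation}\label{frame}
\frac{q-x}{x\ell^2}=Q(u,v):=2u-v^2+\ell^2u^2,\qquad\frac{s-s_1}\ell=v+O(\ell^2).
\end{equation}
On bounded sets, the two left-hand sides form a chart with bounded distortion with respect to $(u,v)$.

For $0\le i<B^{l_*}$ put $\varphi_i=\varphi\cdot w_0(s/\ell_0-i)$. Let $\cO_i$ be the set of area-preserving affine maps whose coefficients, in the frame $(i\ell_0,\ell_0)$, are within $B^{-5}$ of those of the identity. A \emph{block of level $l$} is a set of integers $I=[cB^l,(c+1)B^l)$ with $c\in\Z$. It is the union of $B$ consecutive blocks $I_0,\dots,I_{B-1}$ of level $l-1$. For blocks contained in $I_*=[0,B^{l_*})$, put
\[
\varphi_I=\sum_{i\in I}\varphi_i,\qquad V_I^{(l)}(y)=\sum_{i\in I}\Big(x^{-1}+\sup_{g\in\cO_i^l}|\wt\varphi_i(gy)|^2\Big).
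\]
Here $\cO_i^l$ is the set of products of $l$ elements of $\cO_i$. Note that $\varphi_{I_*}=\varphi$. Let $Y(C)$ be the set of affine lattices in which distinct points are at distance at least $x^{-C}$.

\begin{prop}\label{twelve}
We have $\displaystyle\int_{Y(1)}|\wt\varphi|^{12}\big(V_{I_*}^{(l_*)}\big)^{-5}dm_Y\la H$.
\end{prop}

\begin{proof}
Let $I=[cB^l,(c+1)B^l)$ with $l\ge1$. We work in the frame $(c\ell,\ell)$, where $\ell=\ell_l$. Put
\[
\sigma=\frac H{x\ell^2}=B^{-12}\Big(\frac{\ell_0}\ell\Big)^2,\qquad\text{so that}\qquad\frac{q-x}H=\frac Q\sigma .
\]
Consider the divergence-free affine vector fields
\[
Z_1=-\tfrac12\partial_v,\qquad Z_2=\tfrac13(u\partial_u-v\partial_v),\qquad Z_3=-u\partial_v .
\]
For $\beta\in2\cB\subset\R^3$ let $g_\beta$ be the time-one map of $\sigma(\beta_1Z_1+\beta_2Z_2+\beta_3Z_3)$. It preserves $m_Y$, and $g_\beta^{\pm1}$ map $Y(C)$ into $Y(C+1)$. We check the hypotheses of Proposition \ref{step} for
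\[
T_\beta=g_\beta,\qquad f_j=\wt\varphi_{I_j},\qquad V_j=V_{I_j}^{(l-1)},\qquad V_j^+=V_{I_j}^{(l)}.
\]

Let $i\in I_j$, and let $z$ be a point with $\varphi_i(g_\beta z)\ne0$ for some $\beta\in2\cB$. Its coordinates $(u,v)$ are bounded, $v=(j+O(1))/B$, and $Q\ll\sigma B^6$. Since $\ell^2\le B^{-6}$, \eqref{frame} gives $2u=v^2+O(B^{-6})$. Hence
\[
(Z_1Q,Z_2Q,Z_3Q)=\big(v,\ \tfrac23(u+v^2+\ell^2u^2),\ 2uv\big)=\gamma(v)+O(B^{-6}).
\]
Now $Q(g_\beta z)$ is a function of $\sigma\beta$ with bounded derivatives. So the function
\[
\beta\mapsto\sigma^{-1}Q(g_\beta z)-\beta\cdot\gamma(v)
\]
has gradient $O(B^{-6})$, and its derivatives of order $n\ge2$ are $\ll\sigma^{n-1}\le B^{-6n}$. The arguments $Q/(\sigma B^6)$, $s/\ell_0$ and $s/\ell_*$ of the three cutoffs in $\varphi_i$ also have $\beta$-derivatives $O(B^{-6n})$ of each order $n\ge1$. An affine lattice in $Y(C)$ with $C\ll1$ contains $x^{O(1)}$ such points $z$. This proves (1).

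Next let $i\in I$, and let $z$ have bounded coordinates in the frame $(i\ell_0,\ell_0)$. The map $g_\beta$ changes $s(z)/\ell_0$ by $O(B^6\sigma\ell/\ell_0)$, and it changes $q(z)/(x\ell_0^2)$ by $O(B^6\sigma\ell^2/\ell_0^2)$. Both are $O(B^{-6})$. So $g_\beta$ is within $O(B^{-6})$ of the identity in that frame. Thus $g_\beta g_{\beta'}^{-1}\in\cO_i$, which proves (2).

We apply Proposition \ref{step} with $r=3$ and $D=D_3=6$ at the levels $l_*,\dots,1$, increasing $C$ by $2$ each time. Since $V_{\{i\}}^{(0)}\ge|\wt\varphi_i|^2$, the integral in question is $\la\sum_i\int_Y|\wt\varphi_i|^2dm_Y$, up to a negligible term. Integrating first in $q$, we see that $\int\varphi_i$ is negligible. Also $\sum_i\int|\varphi_i|^2\ll B^6H$. The claim follows from \eqref{siegel}.
\end{proof}

At the lattices that concern us, the weight has its expected size. The proof is an elementary count, which we give in Appendix \ref{app}.

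\begin{lem}\label{square}
If $x^{1/2}e^{-|s_0|}\ge H/5$ and $l\ll1$, then $V_{I_*}^{(l)}(a_{-s_0}\Lambda)\la H$.
\end{lem}

\subsection{Proof of Theorem \ref{hyp}}
Let $y_0=a_{-s_0}\Lambda$, with $s_0$ as in \eqref{bal}. For a small constant $c$, let $\cN$ consist of the maps $n_ba_\tau$, where
\[
n_b(z)=\begin{pmatrix}1&b_1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\b_2&1\end{pmatrix}z+\begin{pmatrix}b_3\\b_4\end{pmatrix},
\]
\[
|b_1|,|b_2|\le cH/x,\qquad|b_3|,|b_4|\le cHx^{-1/2},\qquad|\tau|\le c .
\]
The Haar measure of $\cN$ is $\asymp H^4x^{-3}$.

The map $g\mapsto gy_0$ is injective on $\cN$. Indeed, if $gy_0=g'y_0$, then $a_{s_0}g^{-1}g'a_{-s_0}$ preserves $\Lambda$. By \eqref{bal}, its off-diagonal entries and its translation part are $O(c)$, and its diagonal entries are $1+O(c)$. Its linear part is integral, so it is the identity. Its translation part then lies in $\Z^2$, so it vanishes.

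Near the support of $\varphi$, the map $n_b$ changes $q$ by $O(H)$ and $s$ by $O(H/x)$. Hence $n_b\in\cO_i$ for every $i$. By Lemma \ref{square},
\[
V_{I_*}^{(l_*)}(n_ba_\tau y_0)\le V_{I_*}^{(l_*+1)}(a_\tau y_0)\la H .
\]

Rescale the five parameters to $[-1,1]$. Since $a_\tau$ preserves $q$, the quantity $(q(n_ba_\tau z)-x)/H$ has bounded derivatives of every positive order. Those of $s/\ell_*$ are $O(B^4)$. So Lemma \ref{const} applies to $g\mapsto\wt\varphi(gy_0)$. As $\cN y_0\subset Y(1)$, Proposition \ref{twelve} gives
\[
|\wt\varphi(y_0)|^{12}\la\frac{x^3}{H^4}\cdot H^5\cdot H=x^3H^2 .
\]
Together with \S\ref{loc}, this proves Theorem \ref{hyp}. \qed

\section{Low concentration of Taylor coefficients}\label{seclow}

In this section we prove Theorem \ref{low}. The conventions of Section 2 are used with $x=M$. We may assume that $M$ is large and that $\cC^{-1}\le\delta\le1$. Call a union of at most $\delta\cC$ cells \emph{admissible}.

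\subsection{Fourier decomposition}
Let $L_*=B^{l_*}$ lie in $(MB^{-7},MB^{-6}]$, and let $I_*$ be the block $[0,L_*)$. For $b\ge0$ let $\cS_b$ be the set of integer pairs with
\[
M-bL_*\le m\le2M+bL_*,\qquad N\le n\le2N .
\]
Let $\rho_bMN$ be the largest number of pairs in $\cS_b$ that $\alpha$ maps into one admissible set. We have $M^{-2}\le\rho_b\ll1$ for $b\ll1$. Hence some integer $b\le3/\eps$ satisfies $\rho_{b+1}\le B\rho_b$. Fix this $b$, put $\rho=\rho_b$, and let $E$ be an admissible set that attains $\rho$. It suffices to show that $\rho^{D+1}\la\delta$.

Let $G$ be a sum of nonnegative bump functions, one for each cell of $E$, equal to $1$ on that cell and supported in its double. Let $\cS$ consist of the pairs in $\cS_{b+1}$ with $m\le2M+bL_*$. Every pair in $\cS_b$ can be written as $(m+u,n)$, with $(m,n)\in\cS$ and $u\in I_*$, in $L_*$ ways. All pairs of this form lie in $\cS_{b+1}$. Therefore
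\begin{equation}\label{start}
\rho\le\frac1{MNL_*}\sum_{(m,n)\in\cS}\sum_{u\in I_*}G(\alpha(m+u,n)).
\end{equation}

We use a partition of unity $\{\chi_K\}$ on $\Z$. For large $|\omega|$ it consists of the functions $w_0(B^6\log|\omega|-j)$ restricted to $\pm\omega>0$, with label $K=\pm\exp(jB^{-6})$, for $|K|\ge B^6$. What remains is supported in $|\omega|\le2B^6$, and we split it into single points $K$. Thus $K=0$ or $|K|\ge1$, and $\omega=K(1+O(B^{-6}))$ on the support of $\chi_K$. Moreover
\begin{equation}\label{kernel}
\sum_\omega\chi_K(\omega)e(\omega z)\ll\kappa_K(z):=\frac{W_K}{(1+W_K\|z\|)^2},\qquad W_K=1+|K|B^{-6}.
\end{equation}

Apply this partition to the Fourier series of $G$ in $\alpha_1,\dots,\alpha_{k-1}$. Up to a negligible error, $G$ is a sum of $\la1$ pieces, labelled by $(K_1,\dots,K_{k-1})$ with $|K_j|\le BJ^j$.

The piece with all $K_j=0$ is the average of $G$ over the torus. For fixed $n$, the coefficient $\alpha_k$ is monotone in $m$, with derivative of size $\lambda_{k+1}\le J^{-k}$. So $\alpha_k$ lies in a given interval of length $O(J^{-k})$ for $\ll MN/\max(1,J^k\lambda_k)$ pairs in $\cS_{b+1}$. It follows that this piece contributes $O(\delta)$ to \eqref{start}.

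From now on we fix another piece,
\begin{equation}\label{piece}
f(\alpha)=\sum_{\omega\in\Z^{k-1}}c_\omega(\alpha_k)\,e(\omega_1\alpha_1+\dots+\omega_{k-1}\alpha_{k-1}).
\end{equation}
Here $\omega_j=K_j(1+O(B^{-6}))$ and $c_\omega^{(n)}\ll J^{kn}$. Let $i_0\le k-1$ be the least index with $K_{i_0}\ne0$. Put
\[
K_k=J^k,\qquad h(L)=\max_{1\le j\le k}|K_j|L^{-j}.
\]

\subsection{A weighted moment on a torus bundle}
Let $a_0=t\sqrt N$. For $0\le\eta\le\frac14$ let $\cP(\eta)$ be the space of phases
\[
\phi(u)=a\sqrt{u+\theta}+p_1u+\dots+p_{k-1}u^{k-1},\qquad\frac a{a_0},\frac\theta M\in[\tfrac12-\eta,3+\eta],\quad p\in\T^{k-1},
\]
with the measure $d\mu=(a_0M)^{-1}da\,d\theta\,dp$. For $u\in I_*$ put $\alpha_j(\phi,u)=\phi^{(j)}(u)/j!$. The vector $\alpha(\phi,u)$ of the first $k$ of these is well defined in $\T^{k-1}\times\R$. The phase $\phi_{m,n}$ with $(a,\theta,p)=(t\sqrt n,m,0)$ satisfies $\alpha(\phi_{m,n},u)=\alpha(m+u,n)$.

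Fix $u_0\in I_*$. The numbers $\alpha_j=\alpha_j(\phi,u_0)$, $1\le j\le k+1$, are coordinates on $\cP(\eta)$. Indeed, $\alpha_k$ and $\alpha_{k+1}$ are nonzero constant multiples of $a(u_0+\theta)^{1/2-k}$ and $a(u_0+\theta)^{-1/2-k}$. For fixed $a$ and $\theta$, the map $p\mapsto(\alpha_1,\dots,\alpha_{k-1})$ is an affine automorphism of the torus. In these coordinates
\begin{equation}\label{jac}
d\mu\asymp(\lambda_k\lambda_{k+1})^{-1}\,d\alpha_1\cdots d\alpha_{k+1}.
\end{equation}

Let $\cO=\{z\in\R^k:|K_jz_j|\le B^7\text{ for }j<k,\ |K_kz_k|\le1\}$. For a block $I\subset I_*$ put
\[
f_I(\phi)=\sum_{u\in I}f(\alpha(\phi,u)),\qquad V_I^{(l)}(\phi)=\sum_{u\in I}\Big(M^{-2}+\sup_{z\in l\cO}|f(\alpha(\phi,u)+z)|^2\Big).
\]

The degree of the moment curve available to us depends on the scale. Call $L$ \emph{regular} if $L\ge J$ and there is an index $i\le k-1$ with
\begin{equation}\label{dom}
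|K_j|L^{-j}\le B^{-12}|K_i|L^{-i}\qquad(1\le j\le k,\ j\ne i).
\end{equation}
In that case let $d$ be the largest $j\in\{k,k+1\}$ with $h(L)L^j\lambda_j\ge B^{12}$, and let $d=k-1$ if there is none. Put $r(L)=d-i$. For all other $L$ put $r(L)=0$. Then $r(L)\le k$, so $D_{r(L)}\le D$. Define
\[
\cG=\prod_{l=1}^{l_*}B^{D_{r(B^l)}}.
\]

\begin{prop}\label{moment}
We have $\displaystyle\int_{\cP(0)}|f_{I_*}|^{2D}\big(V_{I_*}^{(l_*)}\big)^{1-D}d\mu\la\delta\,L_*^{D+1}\,\cG^{-1}$.
\end{prop}

\begin{proof}
Let $I=[u_0,u_0+L)$ be a block of level $l\ge1$, and write $r=r(L)$, $h=h(L)$. We apply Proposition \ref{step} to $f_{I_j}$, $V_{I_j}^{(l-1)}$ and $V_{I_j}^{(l)}$. If $r=0$ there is nothing to check. Otherwise, in the coordinates at $u_0$, let $T_\beta$ be the translation
\[
\alpha_j\mapsto\alpha_j+\frac{\beta_{j-i}}{\binom jiK_iL^{j-i}}\qquad(i<j\le d).
\]
Since $|K_i|L^{j-i}=hL^j$, the choice of $d$ shows that $\alpha_k$ and $\alpha_{k+1}$ change by a factor $1+O(B^{-6})$. So $T_{\pm\beta}$ map $\cP(\eta)$ into $\cP(\eta+B^{-1})$. They distort $\mu$ by a bounded factor, by \eqref{jac}.

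For $u\in I$ and $j\le k$, Taylor's formula gives
\begin{multline*}
\alpha_j(\phi,u)=\sum_{j'=j}^{k+1}\binom{j'}j\alpha_{j'}(u-u_0)^{j'-j}\\
+\lambda_{k+2}(u-u_0)^{k+2-j}\,\Phi_j\Big(\frac{u-u_0}M,\frac{\alpha_k}{\lambda_k},\frac{\alpha_{k+1}}{\lambda_{k+1}}\Big),
\end{multline*}
where $\Phi_j$ has bounded derivatives. Replace $\phi$ by $T_\beta\phi$. The sum changes by a linear form in $\beta$ with coefficients $O(1/(hL^j))$. For $j=i$ this form is exactly
\[
K_i^{-1}\,\beta\cdot\gamma\Big(\frac{u-u_0}L\Big).
\]
The remainder does not depend on $\beta$ if $d=k-1$. If $d\ge k$, its $\beta$-derivatives of order $n\ge1$ are
\[
\ll\frac{\lambda_{k+2}L^{k+2-j}}{(hL^d\lambda_d)^n}\le\frac1{hL^j}\Big(\frac LM\Big)^{k+2-d}B^{-12(n-1)}\le\frac{B^{-6n}}{hL^j}.
\]

We have $|K_i|=hL^i$, and $|K_j|\le B^{-12}hL^j$ for $j\ne i$ by \eqref{dom}. Also $\omega_i/K_i=1+O(B^{-6})$. Hence each term of \eqref{piece}, evaluated at $\alpha(T_\beta\phi,u)$, equals $e(\beta\cdot\gamma((u-u_0)/L))$ times a function whose derivatives of order $n$ are $O(B^{-6n})$. This proves (1). The same estimates give
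\[
\alpha_j(T_\beta\phi,u)-\alpha_j(T_{\beta'}\phi,u)\ll\frac{B^6}{hL^j}.
\]
As $i\ne k$, the vector of these differences lies in $\cO$. This proves (2).

Iterating Proposition \ref{step}, we find that, up to a negligible term, the integral is
\[
\la L_*^D\,\cG^{-1}\sum_{u\in I_*}\int_{\cP(1/4)}|f(\alpha(\phi,u))|^2d\mu .
\]
By Parseval's identity in $p$, we may replace $f$ by $G$ here. By \eqref{jac}, the set of $\phi$ for which $\alpha(\phi,u)$ lies in a given cell has measure $O(1/\cC)$. So each of the last integrals is $O(\delta)$.
\end{proof}

\subsection{The total gain}
For $i_0\le j\le k+1$ put
\[
\Xi_j(L)=\begin{cases}h(L)L^j,&j\le k-1,\\ \max(1,h(L)L^j\lambda_j),&j=k,\,k+1.\end{cases}
\]
Let $Z=h(M)F$. Then
\begin{equation}\label{Zlow}
Z\ge|K_{i_0}|\lambda_{i_0}\ge1,\qquad Z\ge J^k\lambda_k,\qquad\Xi_k(M)=\Xi_{k+1}(M)=Z .
\end{equation}

\begin{lem}\label{gain}
We have $\displaystyle\Big(1+\frac MZ\Big)\Big(1+\frac NZ\Big)\,\cG^{-1}\prod_{j=i_0}^{k+1}\Xi_j(M)\la MN$.
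\end{lem}

\begin{proof}
Let $i(L)$ be the least index at which the maximum defining $h(L)$ is attained. It is non-increasing in $L$. Since $|K_j|\le BM$ for all $j$, we have $i(BM)=i_0$. For $i_0\le j\le k+1$ let $L_j$ be the least $L\ge J$ with $i(L)\le\min(j,k-1)$. Then $L_j\le BM$ and $L_{k-1}=L_k=L_{k+1}$.

For $L>L_j$, the slope of $\log\Xi_j$ with respect to $\log L$ is $j-i(L)$, except that it is $0$ if $j\ge k$ and $h(L)L^j\lambda_j<1$. Add these slopes over all $j$ with $L_j<L$. For $L<L_{k-1}$ the sum is empty. For $L>L_{k-1}$ it equals $1+2+\dots+r(L)=D_{r(L)}$, unless one of the following happens:
\begin{itemize}
\item two nonzero terms $|K_j|L^{-j}$ are within a factor $B^{12}$ of each other;
\item $h(L)L^j\lambda_j\in[1,B^{12}]$ for $j=k$ or $j=k+1$.
\end{itemize}
For $L>L_{k-1}$, the quantities in the second condition have slope at least $1$. So the exceptional values of $\log L$ lie in an absolutely bounded number of intervals, each of length at most $24\log B$. The function $r(L)$ also has an absolutely bounded number of jumps. Integrating over $\log L$, we obtain
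\[
\cG^{-1}\prod_{j=i_0}^{k+1}\Xi_j(M)\la\Pi:=\prod_{j=i_0}^{k+1}\Xi_j(L_j).
\]

We claim that $h(L_j)L_j^j\le BJ^j$ for $i_0\le j\le k$. This is clear if $L_j=J$. Otherwise, by continuity, the maximum at $L_j$ is attained at two indices $i'<i''$ with $i'\le j\le i''$. Then $h(L_j)L_j^j$ is the corresponding weighted geometric mean of $|K_{i'}|\le BJ^{i'}$ and $|K_{i''}|\le BJ^{i''}$. This proves the claim.

At $L=L_{k-1}$ we have
\[
\Xi_{k-1}\Xi_{k+1}=\max\big(\Xi_{k-1},\,(hL^k)^2\lambda_{k+1}\big)\la\max\big(\Xi_{k-1},\,J^{2k}\lambda_{k+1}\big).
\]
By \eqref{cond}, $J^{2k}\lambda_{k+1}\le\min(J^{k-1},\lambda_{k-1})$. The first of these two bounds gives $\Pi\la\cC\le MN$. This proves the lemma if $Z\ge M$.

Suppose that $Z<M$. Then $i_0=k-1$ by \eqref{Zlow}, because $\lambda_{k-2}\ge M$. Hence $\Xi_{k-1}(L_{k-1})=|K_{k-1}|$, and the second bound gives $\Pi\la Z\max(1,J^k\lambda_k)$. Finally $\max(1,J^k\lambda_k)\le\min(N,Z)$ by \eqref{cond} and \eqref{Zlow}. So $(1+M/Z)(1+N/Z)\Pi\la MN$ in this case too.
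\end{proof}

\subsection{Proof of Theorem \ref{low}}
For $(m,n)\in\cS$ let $\cN_{m,n}\subset\cP(0)$ be the box
\[
|a-t\sqrt n|\le\frac{ca_0}Z,\qquad|\theta-m|\le\frac{cM}Z,\qquad|p_j|\le\begin{cases}c,&j<i_0,\\ c/\Xi_j(M),&j\ge i_0,\end{cases}
\]
where $c$ is a small constant. Its measure is $\asymp\prod_{j=i_0}^{k+1}\Xi_j(M)^{-1}$. A point lies in $\ll(1+M/Z)(1+N/Z)$ of these boxes.

Rescale the box to $[-1,1]^{k+1}$. For $u\in I_*$ and $i_0\le j\le k$, the derivatives of positive order of $\alpha_j(\phi,u)$ are $\ll c/(h(M)M^j)$, and $|K_j|\le h(M)M^j$. The function $f$ does not depend on $\alpha_j$ for $j<i_0$. So Lemma \ref{const} applies to $f_{I_*}$ on the box. For the same reason, on the box we have
\[
V_{I_*}^{(l_*)}\le V_{m,n}:=V_{I_*}^{(l_*+1)}(\phi_{m,n}).
\]
Proposition \ref{moment} and Lemma \ref{gain} now give
\begin{equation}\label{sum1}
\sum_{(m,n)\in\cS}|f_{I_*}(\phi_{m,n})|^{2D}\,V_{m,n}^{1-D}\la\delta\,MN\,L_*^{D+1}.
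\end{equation}

It remains to bound the weights. Put $\kappa(z')=\prod_{j<k}\kappa_{K_j}(z'_j)$. This function has bounded integral over $\T^{k-1}$, so $f\ll1$ by \eqref{kernel}. Translation by the first $k-1$ coordinates of an element of $(l_*+1)\cO$ changes $\kappa$ by a factor $\la1$. Hence
\[
\sup_{z\in(l_*+1)\cO}|f(\alpha+z)|^2\la\int_{\T^{k-1}}1_{E'}\big(\alpha-(z',0)\big)\,\kappa(z')\,dz',
\]
where $E'$ consists of the cells within $O(1)$ grid steps of $E$. Every translate of $E'$ is covered by $O(1)$ admissible sets. Since $\rho_{b+1}\le B\rho$ and $M^{-2}\le\rho$, we get
\begin{equation}\label{sum2}
\sum_{(m,n)\in\cS}V_{m,n}\la\rho\,MN\,L_* .
\end{equation}

Apply H\"older's inequality with exponents $2D$, $2D/(D-1)$ and $2$. By \eqref{sum1} and \eqref{sum2},
\[
\frac1{MNL_*}\sum_{(m,n)\in\cS}|f_{I_*}(\phi_{m,n})|\la\delta^{\frac1{2D}}\rho^{\frac{D-1}{2D}}.
\]
We sum over the pieces of $G$ in \eqref{start} and obtain $\rho\la\delta+\delta^{\frac1{2D}}\rho^{\frac{D-1}{2D}}$. Hence $\rho^{D+1}\la\delta$. \qed

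\section{Proof of Theorem \ref{main}}

In this section $\eps$ may change by a bounded factor from line to line.

\subsection{Square-root cancellation in short sums}

\begin{prop}\label{weyl}
Assume \eqref{cond}. For any $\vartheta\in\R$ and any intervals $I_n\subset[M,2M]$,
\[
S:=\sum_{N\le n\le2N}\Big|\sum_{m\in I_n}e(t\sqrt{mn}+\vartheta m)\Big|\ll M^{1+\eps}NJ^{-1/2}.
\]
\end{prop}

\begin{proof}
Put
\[
W(\alpha)=\max_{J'\le J}\Big|\sum_{j\le J'}e(\vartheta j+\alpha_1j+\dots+\alpha_kj^k)\Big| .
\]
Replace $m$ by $m+j$ and average over $1\le j\le J$. This costs $O(NJ)$, which is acceptable. Since $J^{k+1}\lambda_{k+1}\le1$, the remainder after the Taylor polynomial of degree $k$ has bounded variation in $j$. Partial summation gives
\[
S\ll NJ+J^{-1}\sum_{m,n}W(\alpha(m,n)).
\]

Partial summation also shows that $W$ changes by a bounded factor within a cell. Complete the sum to remove the maximum, and apply \eqref{VMV} with $r=k-1$. For each fixed $\alpha_k$ this gives
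\[
\int_{\T^{k-1}}W^{k(k-1)}\ll M^\eps J^{k(k-1)/2}.
\]
Hence, among the cells that meet $|\alpha_k|\ll\lambda_k$, at most $O(M^\eps u^{-k(k-1)}\cC)$ contain a point with $W\ge uJ^{1/2}$. For $k=4,5$ we have $k(k-1)\ge D+1$. So for $u\ge1$, Theorem \ref{low} shows that $W(\alpha(m,n))\ge uJ^{1/2}$ holds for $\ll M^{1+\eps}N/u$ pairs. Summing over dyadic $u\le J^{1/2}$, we get $\sum_{m,n}W\ll M^{1+\eps}NJ^{1/2}$.
\end{proof}

\subsection{The low frequencies}
Let $c(n)$ denote either $d(n)$ or $r(n)$.

\begin{prop}\label{lowfreq}
If $t\asymp x^{1/2}$ and $1\le X\le x^{2/7}$, then
\[
\sum_{n\le X}c(n)\,e(t\sqrt n)\ll X^{\frac34}x^{\frac5{84}+\eps}.
\]
\end{prop}

\begin{proof}
We have $d=1*1$ and $r=4(1*\chi_4)$, and $\chi_4(m)$ is a linear combination of $e(\pm m/4)$. Split the convolution into dyadic ranges, and put the longer variable inside. It then suffices to prove the stated bound for the sum $S$ of Proposition \ref{weyl}, with $N\le M$ and with $X$ now denoting $MN\le x^{2/7}$. Thus $M\ge X^{1/2}$ and $F\asymp(xX)^{1/2}$. Put
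\[
J=\lfloor c_0X^{1/2}x^{-5/42}\rfloor\le c_0X^{1/12},
\]
where $c_0$ is a small constant. If $J=0$, the trivial bound $S\ll X$ suffices. Otherwise $XJ^{-1/2}\asymp X^{3/4}x^{5/84}$, and we have $J^5\le M$ and $J^{10}\le X$.

\emph{Case 1: $M^4\le F$.} Take $k=5$. Then $\lambda_4\ge1$, and
\[
J^6\lambda_6\ll c_0X^{\frac12}x^{-\frac3{14}},\qquad\frac{J^5\lambda_5}N=\frac{J^5F}{M^4X}\ll c_0x^{-\frac2{21}},\qquad\frac{J^{15}\lambda_5}X\ll c_0X^{\frac92}x^{-\frac97}.
\]
All three are at most $1$ if $c_0$ is small. So \eqref{cond} holds, and Proposition \ref{weyl} applies.

\emph{Case 2: $M^3\le F<M^4$.} Take $k=4$. Then $\lambda_3\ge1>\lambda_4$. Hence $J^5\lambda_5\le J^5/M\le1$ and $\cC\le J^{10}\le X$. Also
\[
\frac{J^4\lambda_4}N=\frac{J^4F}{M^3X}\le\frac{J^4F^{1/4}}X\ll c_0X^{\frac98}x^{-\frac{59}{168}}\le c_0x^{-\frac5{168}}.
\]
Again Proposition \ref{weyl} applies.

\emph{Case 3: $F<M^3$.} Van der Corput's fourth derivative test \cite[Theorem 5.13]{Tit86} bounds each inner sum by $O(M\lambda_4^{1/14}+M^{3/4}\lambda_4^{-1/14})$. Here $\lambda_4\le F^{-1/3}$ and $M\le X\ll F^{4/9}$. Therefore
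\[
S\ll X\big(F^{-\frac1{42}}+F^{-\frac1{18}}\big)\ll Xx^{-\frac1{84}}\le X^{\frac34}x^{\frac5{84}}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\cE$ be $\Delta$ or $P$, extended by zero to $(-\infty,1)$. Fix an even Schwartz function $\eta$ whose Fourier transform equals $1$ on $[-\frac12,\frac12]$ and is supported in $[-1,1]$. Put
\[
\cE_H(x)=\int\cE(x+Hu)\,\eta(u)\,du .
\]
Since $c(n)\ll n^\eps$, we have $\cE(x)-\cE_4(x)\ll x^\eps$.

Let $\Psi(v)=\int_v^\infty(\eta(u)-\frac12\eta(u/2))\,du$. This is a Schwartz function whose Fourier transform is supported in $\frac14\le|\omega|\le1$. The integrand has vanishing moments, so the smooth main term contributes $O(1)$ to $\cE_H-\cE_{2H}$. Thus for $4\le H\le x^{1/2}$,
\[
\cE_H(x)-\cE_{2H}(x)=\sum_nc(n)\,\Psi\Big(\frac{n-x}H\Big)+O(1)\ll x^{\frac14+\eps}H^{\frac16}
\]
by Theorem \ref{hyp}. For $c=d$ we used $\xi=0$. For $c=r$ we used $\xi=(\pm\frac14,0)$, with $x/4$ and $H/4$ in place of $x$ and $H$. Let $H_0\asymp x^{5/14+\eps}$ be a power of $2$. Summing over dyadic $H$ gives
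\[
\cE(x)-\cE_{H_0}(x)\ll x^{\frac14+\frac5{84}+\eps}=x^{\frac{13}{42}+\eps}.
\]

For $y\asymp x$, the truncated Voronoi formulas \cite[Chapters 3 and 13]{Ivi85} state that
\begin{align*}
\Delta(y)&=\frac{y^{1/4}}{\pi\sqrt2}\sum_{n\le x}\frac{d(n)}{n^{3/4}}\cos\Big(4\pi\sqrt{ny}-\frac\pi4\Big)+O(x^\eps),\\
P(y)&=-\frac{y^{1/4}}\pi\sum_{n\le x}\frac{r(n)}{n^{3/4}}\cos\Big(2\pi\sqrt{ny}+\frac\pi4\Big)+O(x^\eps).
\end{align*}
In $\cE_{H_0}(x)$ we cut $\eta$ off smoothly to $|u|\le x^\eps$, with negligible error, and insert these formulas with $y=x+H_0u$. For $n>x^{2/7}$ the phase has $u$-derivative $\asymp H_0(n/x)^{1/2}\gg x^\eps$, and each further derivative gains a factor $H_0/x$. Repeated integration by parts shows that these terms are negligible. By Proposition \ref{lowfreq} and partial summation, the terms with $n\le x^{2/7}$ contribute $O(x^{1/4+5/84+\eps})$. Hence $\cE_{H_0}(x)\ll x^{13/42+\eps}$, and the theorem follows. \qed

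\appendix
\section{Proof of Lemma \ref{square}}\label{app}

Let $R_i$ be the parallelogram $|u|,|v|\le3$ in the frame $(s_0+i\ell_0,\ell_0)$. For $g\in\cO_i^l$, the function $z\mapsto\varphi_i(ga_{-s_0}z)$ is supported in $R_i$. Its integral is negligible, and its derivatives of order $n$ in this frame are $O(B^{12n})$. The $R_i$ have bounded overlap and area $\asymp x\ell_0^3$, and there are at most $\ell_0^{-1}$ of them. On each of them
\[
q(z)-x\ll H_1:=x\ell_0^2=B^{12}H,\qquad\min(z_1,z_2)\gg H .
\]
The terms $x^{-1}$ in $V_{I_*}^{(l)}$ contribute $O(1)$.

\subsection*{The case $H\le x^{1/3}$}
It suffices to show that there are $\la H$ pairs $z,z'\in\Lambda$ lying in a common $R_i$. By the divisor bound, the number of possible $z$ is $\la H$. For $z'\ne z$ write $z'-z=j(b_1,b_2)$, with $j\ge1$ and $(b_1,b_2)$ primitive. Put $c=|b_1b_2|$. If $c=0$, then $jH\ll|q(z')-q(z)|\ll H_1$. So $j\la1$, and these pairs are acceptable.

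Let $c\ge1$. We have $j|b_1|\ll\ell_0z_1$ and $j|b_2|\ll\ell_0z_2$, so $j^2c\ll H_1$. Put $L_\pm=b_2z_1\pm b_1z_2$. From $q(z')-q(z)=jL_++j^2b_1b_2$ we get $L_+\ll H_1/j$. Hence
\[
L_-^2=L_+^2-4b_1b_2\,q(z)=-4b_1b_2x+O(H_1^2j^{-2}).
\]
Since $H_1^2=o(x)$, it follows that $|L_-|=2(cx)^{1/2}+O(H_1^2j^{-2}(cx)^{-1/2})$.

The values of $L_-$ on $\Lambda$ differ by integers, and each value determines a line of $\Lambda$ parallel to $(b_1,b_2)$. Along such a line, $q$ is a quadratic polynomial in an integer variable with leading coefficient $b_1b_2$. So the line contains $O((H_1/c)^{1/2})$ points with $q-x\ll H_1$. The number of pairs is therefore
\[
\ll\sum_{\substack{b_1,b_2\\1\le c\ll H_1}}\ \sum_{j^2\ll H_1/c}\Big(1+\frac{H_1^2}{j^2(cx)^{1/2}}\Big)\Big(\frac{H_1}c\Big)^{1/2}\ll\Big(H_1+\frac{H_1^{5/2}}{x^{1/2}}\Big)\log^2x\la H .
\]

\subsection*{The case $H>x^{1/3}$}
Let $z$ be the centre of $R_i$, and put
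\[
R_i^*=\{\omega\in\R^2:\ \ell_0^2|\omega_1z_1+\omega_2z_2|\le B^{13},\ \ell_0|\omega_1z_1-\omega_2z_2|\le B^{13}\}.
\]
Let $n_i$ be the number of nonzero integer points in $R_i^*$. By Poisson summation, $\wt\varphi_i(ga_{-s_0}\Lambda)\ll x\ell_0^3n_i$, up to a negligible term. As $(x\ell_0^3)^2\la H^3/x$, it suffices to show that
\[
\sum_in_i^2\la X_0:=x/H^2 .
\]

The set $R_i^*$ is convex and symmetric, and its area is $\la(x\ell_0^3)^{-1}\le1$. It therefore contains $\la1$ primitive vectors, because two consecutive ones that are not opposite span a triangle of area at least $\frac12$. Group the points of $R_i^*$ by direction and apply the Cauchy--Schwarz inequality. This gives
\[
\sum_in_i^2\la\sum_{\omega\in\Z^2\setminus\{0\}}\gcd(\omega_1,\omega_2)\ \#\{i:\omega\in R_i^*\}.
\]

Put $c=|\omega_1\omega_2|$. If $\omega\in R_i^*$, then $|\omega_1|z_1$ and $|\omega_2|z_2$ are $\la x/H$, so $c\la X_0$. For $c\ne0$ we have
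\[
|\omega_1z_1-\omega_2z_2|\ge2(cx)^{1/2}\,\big|s(z)-\tfrac12\log|\omega_2/\omega_1|\big| .
\]
So $\omega$ lies in $\la1+\ell_0^{-2}(cx)^{-1/2}\la(X_0/c)^{1/2}$ of the sets $R_i^*$. Writing $j$ for the greatest common divisor and $c=j^2c'$, we see that these $\omega$ contribute
\[
\la X_0^{1/2}\sum_{j\ge1}\ \sum_{c'\la X_0/j^2}\frac{d(c')}{\sqrt{c'}}\la X_0 .
\]
If $c=0$ and $\omega\in R_i^*$, then $|\omega|\la(\ell_0H)^{-1}$. These $\omega$ contribute $\la\ell_0^{-3}H^{-2}\le x^{3/2}H^{-7/2}\le X_0$. This completes the proof. \qed

\end{document}
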